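\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{utv}{Proposition}
\newtheorem*{dfn}{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Bc}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}
\title{Irreducible families of elliptic solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral curve of an elliptic finite-gap potential is an algebraic
function of the elliptic curve. We study which spectral curves are
branches of the same function. In every genus $g\geqslant3$ we prove
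that the Treibich--Verdier type is asymptotically a complete invariant:
as the number of poles grows, one irreducible family contains all but a
vanishing proportion of the primitive spectral curves of a given type.
The proof connects the cusps of the families by complex and by $p$-adic
analytic continuation.
\end{abstract}
\maketitle

\section*{Introduction}

The Schr\"odinger equation
\begin{equation}\label{eq:shr}
-\psi_{xx}+u(x)\psi=\lambda\psi,\qquad
u(x)=2\sum_{i=1}^n\wp(x-x_i)+\mathrm{const},
\end{equation}
is finite-gap for special positions of the poles $x_i$. It then has a
spectral curve
\begin{equation}\label{eq:curve}
\Gamma:\quad w^2=R(\lambda)=\prod_{j=0}^{2g}(\lambda-\lambda_j).
\end{equation}
The problem of describing all such potentials and curves goes back to
Dubrovin and Novikov \cite{DN} and to Airault, McKean and Moser
\cite{AMM}. Following Krichever \cite{Kr}, Treibich and Verdier
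\cite{TV} identified the curves with hyperelliptic tangential covers of
the torus, and proved that there are finitely many of them for a given
lattice and a given $n$.

The best known examples are Darboux's potentials \cite{Da}, for which
\eqref{eq:shr} is a form of Heun's equation. Smirnov \cite{Sm02} gave
methods for computing their spectral curves, and showed that the roots
of $R$ fall into at most four groups, one for each class of Heun
polynomials. In this case the coefficients of $R$ are polynomials in the
values $e_1,e_2,e_3$ of $\wp$ at the half-periods. In general they are
many-valued algebraic functions of the $e_i$. Examples can be found in
\cite{Sm94}. Even potentials with one or two further pairs of poles were
counted by Treibich \cite{Tr}; see also \cite{CWW}.

To classify elliptic finite-gap potentials one therefore has to list
these algebraic functions, which we call \emph{families}. Besides $g$
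and $n$, a family has two known invariants. One records whether the
given lattice is the full lattice of periods; if so, the family is
\emph{primitive}. The other is the \emph{type}
$T=(T_0,T_1,T_2,T_3)$, the numbers of roots of $R$ over the four
half-periods. For Heun's equation these are the sizes of Smirnov's four
groups. The type of a primitive family is \emph{admissible}: at least
three $T_i$ are nonzero, and
\begin{equation}\label{eq:type}
\sum T_i=2g+1,\qquad T_0+1\equiv T_1\equiv T_2\equiv T_3\equiv n\pmod 2.
\end{equation}

For $g=1$ the families are modular curves. For $g=2$ the complementary
elliptic differential has a double zero, so the families correspond to
$SL_2(\Z)$-orbits of square-tiled surfaces in the stratum
$\mathcal H(2)$. These were classified by Hubert and Leli\`evre
\cite{HL} for prime $n$ and by McMullen \cite{Mc} for all $n$. For
$g\geqslant3$ there is no such model, and we know of no earlier
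irreducibility theorem in fixed genus for large $n$. We prove the
following.

\begin{thm}\label{thm:main}
Let $g\geqslant3$. There is $C_g>0$ such that, for every $\veps>0$,
every $n\geqslant n_0(g,\veps)$ and every admissible type $T$:
\begin{enumerate}
\item one primitive family of type $T$ has at least $C_g\,n^{2g-1}$
sheets over the plane $e_1+e_2+e_3=0$;
\item all other primitive families of type $T$ together have at most
$\veps\,n^{2g-1}$ sheets.
\end{enumerate}
\end{thm}

Thus almost all primitive spectral curves with given $g$, $n$, $T$ are
analytic continuations of one another. The large family is unique, hence
defined over $\Q$, and Hilbert's irreducibility theorem gives an
arithmetic form of the result.

\begin{cor}
Let $g\geqslant3$ and $\veps>0$, and let $n$ be large. For all rational
$(e_1,e_2,e_3)$ outside a thin set, a single orbit of
$\mathrm{Gal}(\overline\Q/\Q)$ contains a proportion at least $1-\veps$
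of the primitive spectral curves of each admissible type.
\end{cor}

We do not prove that the small families in (2) are absent.

As in \cite{HL,Mc}, the plan is to label the cusps and to connect them.
Section 1 recalls known facts. In Section 2 the cusps are labelled by
partitions of $n$ with twists. Section 3 constructs complex paths
between cusps. Section 4 constructs further connections by means of
$p$-adic Whittaker groups, where the prime depends on the cusp. Section
5 shows that these two kinds of connection suffice.

\section{Spectral curves of elliptic finite-gap potentials}

All spectral curves are smooth, and $R$ is taken up to a shift of
$\lambda$. Let $\alpha_j,\beta_j$ be a symplectic basis of cycles,
$\omega_j$ the normalized holomorphic differentials and $B$ the period
matrix. With $z=\sqrt\lambda$, define $U\in\Bc^g$ by
$\omega_j\sim-(\pi\ii)^{-1}U_j\,d(z^{-1})$ at infinity. For $x\in\Bc$
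define real vectors $\mu(x),\nu(x)$ and a class $[x]\in H_1(\Gamma,\R)$
by
\[
xU/\pi=\nu(x)+B\mu(x),\qquad
[x]=\sum\bigl(\nu_j(x)\alpha_j+\mu_j(x)\beta_j\bigr).
\]

\begin{dfn}
Let $\Lambda$ be a lattice with oriented basis $a,b$. The curve $\Gamma$
is an \emph{elliptic soliton} of degree $n$ if $[a]$ and $[b]$ are
integral and $[a]\cdot[b]=n$. It is \emph{primitive} if $[a]$ and $[b]$
are independent modulo every prime.
\end{dfn}

We rescale so that $a=\pi$ and $b=\pi\tau$, and we write a linear form on
$\Lambda$ as the pair of its values at $a$ and $b$. The conditions are
then
\begin{equation}\label{eq:main}
U=\nu(a)+B\mu(a),\qquad \tau U=\nu(b)+B\mu(b),
\end{equation}
with integral $\mu,\nu$, and
$n=\sum n_j$, where $n_j=\nu_j(a)\mu_j(b)-\nu_j(b)\mu_j(a)$.

\begin{utv}[\cite{BBEIM,GW}]
If $\Gamma$ is an elliptic soliton, then for generic $D$ the potential
$u=-2\partial_x^2\log\theta(xU/\pi+D)+\mathrm{const}$ has the form
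\eqref{eq:shr} and has spectral curve $\Gamma$. The roots of $R$ are the
periodic and antiperiodic eigenvalues of odd algebraic multiplicity for
the period $a$. The mean of $u$ over this period does not depend on $D$.
\end{utv}

The Abel image of a root of $R$, with base point $\infty$, is a
half-period, that is, a class $\xi\in H_1(\Gamma,\Z/2)$. We call the form
$x\mapsto\xi\cdot[x]$ in $\mathrm{Hom}(\Lambda,\Z/2)$ the \emph{colour} of
the root. The four colours correspond to the four half-periods of
$\Lambda$, and the type counts the roots of each colour. The classes
$\xi$ have sum zero and their differences span $H_1(\Gamma,\Z/2)$. Hence
the colours have sum zero, and a primitive soliton has at least three
colours.

\begin{utv}[\cite{TV}]
A curve is an elliptic soliton of degree $n$ exactly when
$x\mapsto xU/\pi$ induces a homomorphism $\Bc/\Lambda\to\Jac\Gamma$
which pulls the theta divisor back to a divisor of degree $n$. This is
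an algebraic condition on $(e_1,e_2,e_3,R)$. The type satisfies
\eqref{eq:type}.
\end{utv}

A \emph{family} is an irreducible component of this variety which
dominates the $e$-plane. Families are stable under rescaling and under
analytic continuation in $\tau$. The numbering of the $e_i$ marks
$\Lambda/2\Lambda$.

\begin{utv}[\cite{MD}, {\cite[Ch.~VI, IX]{GP}}]\label{utv:whit}
Let $p$ be an odd prime. Suppose that the involutions
\[
\iota_0(z)=-z,\qquad \iota_j(z)=\kappa_j+\frac{\veps_j}{z-\kappa_j}
\quad(j=1,\dots,g)
\]
of $\mathbb P^1(\Bc_p)$ generate a discontinuous free product $W$ for
which $\infty$ is an ordinary point. The subgroup $G$ of even words is
free on $\gamma_j=\iota_j\iota_0$. It uniformizes a curve
\eqref{eq:curve} with
\[
\lambda(z)=z^2+\sum_{1\ne w\in\langle\iota_0\rangle\backslash W}
\bigl((wz)^2-(w\infty)^2\bigr),
\]
whose roots are $\lambda(0)$ and $\lambda(\kappa_j\pm\sqrt{\veps_j})$.

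Its Jacobian is $(\Bc_p^*)^g$ modulo the columns of
$Q_{jl}=Q(\gamma_j,\gamma_l)$, where $Q$ is a symmetric
bimultiplicative pairing on $G$. Let $\gamma^\pm$ denote the fixed
points of $\gamma$. Then $Q_{jl}$ is the product of the cross-ratios of
$\gamma_j^\pm,w\gamma_l^\pm$ over
$w\in\langle\gamma_j\rangle\backslash G/\langle\gamma_l\rangle$; for
$j=l$ the factor $w=1$ is replaced by the multiplier of $\gamma_j$. The
coordinates of the Abel map are $1-2U_j/z+\dots$, where
$U_j=U(\gamma_j)$ and the function
\[
U(\gamma)=\frac12\sum_{w\in G/\langle\gamma\rangle}(w\gamma^+-w\gamma^-)
\]
is additive in $\gamma$.
\end{utv}

\section{Elliptic solitons near a cusp}

Consider polynomials with narrow pairs of roots,
\[
R=R_0(\lambda)\prod_{j=h+1}^g
\bigl((\lambda-\kappa_j^2)^2-\delta_j\kappa_j^4\bigr),
\qquad \deg R_0=2h+1.
\]
For $j>h$ let $\alpha_j$ encircle the $j$th pair, and put
$Q_j=e^{2\pi\ii B_{jj}}$. Call a vector $\kappa$ \emph{separated} if
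$|\kappa_j\pm\kappa_l|\geqslant c_0|\kappa_j|>0$ for $j\ne l$, with a
fixed $c_0>0$.

\begin{lem}\label{lem:chart}
\textup{(a)} Let $R_0=\lambda$, let $\kappa$ be separated and let
$\delta=\max|\delta_j|$ be small. Then $U_j=\kappa_j(1+O(\delta))$,
$Q_j=\delta_j(1+O(\delta))/64$, and
\begin{equation}\label{eq:offd}
B_{jl}=\frac1{\pi\ii}\log\frac{U_j-U_l}{U_j+U_l}+O(\delta)
\qquad(j\ne l).
\end{equation}
The constants depend only on $g$ and $c_0$. In particular, separated $U$
and small $Q$ are holomorphic coordinates.

\textup{(b)} Let $h=g-1$, let $R_0$ stay in a compact set of polynomials
with simple roots, and let $\kappa_g\to\infty$, $\delta_g\to0$. Take the
first $2h$ cycles from the curve $w^2=R_0$. Then $U_j$ and $B_{jl}$
$(j,l\leqslant h)$ tend to those of this curve, $B_{jg}\to0$,
$U_g\sim\kappa_g$ and $Q_g\sim\delta_g/64$.
\end{lem}

\begin{proof}
(a) The functions $U_j/\kappa_j$, $\log(Q_j/\delta_j)$ and $B_{jl}$ are
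holomorphic at $\delta=0$ \cite[Ch.~III]{Fay}. There
$2\pi\ii\,\omega_j=d\log\frac{z-\kappa_j}{z+\kappa_j}$, which gives the
main terms. By the Schwarz lemma it remains to bound these functions
when all $|\delta_j|$ equal a small constant $\eta$.

Put $\phi_j=\kappa_j\prod_{l\ne j}(\lambda-\kappa_l^2)\,d\lambda/(2\pi\ii w)$.
Outside the discs $|z\pm\kappa_l|<c_0|\kappa_l|/3$ this is the limiting
form of $\omega_j$ times $1+O(\eta)$. So the matrix
$\oint_{\alpha_l}\phi_j$ differs from the identity by
$O(\eta\min(1,|\kappa_j/\kappa_l|))$. The $\beta$-periods along radial
paths bent around the discs are bounded. This gives the required bounds.

(b) Argue in the same way with the forms
$(\lambda-\kappa_g^2)\lambda^i d\lambda/w$, $i<h$, and
$\kappa_g\lambda^hd\lambda/w$. The former tend to the holomorphic forms
of $w^2=R_0$, and their $\alpha_g$- and $\beta_g$-periods tend to zero.
The latter has periods $O(1/\kappa_g)$ on the first $2h$ cycles, and is
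asymptotic to $d\log\frac{z-\kappa_g}{z+\kappa_g}$ for large $z$ away
from the pair.
\end{proof}

When the $|U_j|$ are distinct, write $j\prec l$ if $|U_j|>|U_l|$. Call
the basis \emph{adapted} if \eqref{eq:offd} holds with the principal
logarithm whenever $j\prec l$. This fixes the $\beta$-cycles up to
$\beta_j\to\beta_j+k\alpha_j$. Evaluating the limiting Abel map at $z=0$
and $z=\kappa_j$, we find the colours in an adapted basis. The unpaired
root has colour $\sum_l\mu_l$, and the $j$th pair has colours
\begin{equation}\label{eq:col}
\nu_j+\sum_{l\prec j}\mu_l\quad\text{and}\quad
\nu_j+\mu_j+\sum_{l\prec j}\mu_l\pmod2.
\end{equation}

Let $\Theta$ be the off-diagonal part of $B$. Put
$\tilde\nu=\nu+\Theta\mu$, and form $\tilde n_j$ from $\mu,\tilde\nu$.
Equations \eqref{eq:main} become
\begin{equation}\label{eq:diag}
U_j=\frac{\tilde n_j}{\mu_j(b)-\tau\mu_j(a)},\qquad
B_{jj}=\frac{\tau\tilde\nu_j(a)-\tilde\nu_j(b)}{\mu_j(b)-\tau\mu_j(a)}.
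\end{equation}
For $\Theta=0$ they give
\begin{equation}\label{eq:zero}
U^0_j=\frac{n_j}{\mu_j(b)-\tau\mu_j(a)},\qquad
\im B^0_{jj}=\frac{n_j\im\tau}{|\mu_j(b)-\tau\mu_j(a)|^2}.
\end{equation}

\begin{lem}\label{lem:solve}
Let $\mu,\nu$ be real and let $U^0$ be separated. Let $\Theta^0$ be a
branch of the main term of \eqref{eq:offd} at $U^0$. Suppose that, for
all $\Theta$ within distance $1$ of $\Theta^0$, formulas
\eqref{eq:diag} give sufficiently small $U_j/U_j^0-1$ and $Q_j$. Then
\eqref{eq:main} has exactly one solution as in Lemma
\textup{\ref{lem:chart}(a)} with $\Theta$ in this ball. It is
holomorphic in $\tau$ and continuous in $\mu,\nu$.
\end{lem}

\begin{proof}
Send $\Theta$ to the off-diagonal periods of the curve with coordinates
\eqref{eq:diag}. This holomorphic map takes the ball into a much smaller
concentric ball, so it is a contraction there.
\end{proof}

The next lemma applies to every soliton. The use of Floquet eigenvalues
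in this setting comes from \cite{GW}.

\begin{lem}\label{lem:hill}
Normalize $\lambda$ so that $u$ has mean zero over the period $\pi$, and
put $y=\im\tau/n$. The roots of $R$ lie in the discs
$|\lambda-s^2|\leqslant Cy^{-4}$, $s=0,1,2,\dots$, where $C$ is
absolute. A disc which meets no other contains exactly one root if
$s=0$, and none or two if $s>0$.
\end{lem}

\begin{proof}
We have $u=2\sum\sin^{-2}(x-x_i)$, summed over all poles modulo $\pi$.
The periodic function $v\mapsto\sum|\sinh(v-\im x_i)|^{-1/2}$ has mean
$O(1/y)$. So $|u|\leqslant Cy^{-4}$ on some line $\im x=v$. On this line
our operator is a bounded perturbation of $-\partial_x^2$. The latter
has the simple eigenvalue $0$ and the double periodic or antiperiodic
eigenvalues $s^2$.
\end{proof}

\begin{thm}\label{thm:cusps}
For large $\im\tau$, the sheets of all families of genus $g$ and degree
$n$ correspond bijectively to the triples of integer vectors $(s,m,t)$
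with
\[
0<s_1<\dots<s_g,\qquad m_j>0,\qquad \sum s_jm_j=n,\qquad t_j\in\Z/m_j.
\]
The sheet solves \eqref{eq:main} in an adapted basis, with
$\mu_j=(0,m_j)$ and $\nu_j=(s_j,t_j)$. As $q=e^{\pi\ii\tau}\to0$, its
roots tend to $0,s_1^2,s_1^2,\dots,s_g^2,s_g^2$, and
\begin{equation}\label{eq:lead}
\delta_j\sim C_j(s,m)\,e^{-2\pi\ii t_j/m_j}q^{2s_j/m_j},
\qquad C_j(s,m)\ne0.
\end{equation}
\end{thm}

\begin{proof}
By Lemma \ref{lem:hill}, along any algebraic branch the roots converge
as stated for some $s$. So Lemma \ref{lem:chart}(a) applies, $U\to s$,
and $\im B_{jj}\to\infty$. The integers $\mu,\nu$ are constant along the
branch. The first equation of \eqref{eq:main} forces $\mu(a)=0$ and
$\nu(a)=s$. The second reads $\tau s=t+Bm$, which gives $m_j>0$ and
\eqref{eq:lead}. The freedom in $\beta_j$ changes $t_j$ by multiples of
$m_j$. Conversely, Lemma \ref{lem:solve} gives exactly one branch for
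each triple.
\end{proof}

We call $(s,m,t)$ a \emph{cusp}, $t$ its \emph{twist}, and the class of
$a$ in $\Lambda/2\Lambda$ its \emph{direction}. Its $j$th pair of roots
is the $j$th \emph{gap}. By \eqref{eq:col} this gap has colours
\begin{equation}\label{eq:gapcol}
\Bigl(s_j,\ t_j+\sum_{l>j}m_l\Bigr),\qquad
\Bigl(s_j,\ t_j+\sum_{l\geqslant j}m_l\Bigr).
\end{equation}
The two colours differ exactly when $m_j$ is odd. For even $m_j$ they
determine $t_j$ modulo $2$. Replacing $b$ by $b+ka$ replaces $t$ by
$t+ks$, and for even $k$ it preserves the marking. So $(s,m,t)$ and
$(s,m,t+2s)$ lie in one family.

\section{Complex continuation between cusps}

In this section and in Section 5, $n$ tends to infinity along a
sequence. We pass to subsequences freely, and all assertions are for
large $n$. \emph{Fixed} means independent of $n$. A quantity is
\emph{macroscopic} if its ratio to $n$ has a positive limit.

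\begin{dfn}
A cusp is \emph{wide} if $s,t$ are fixed and all $m_j$ are macroscopic.
It is \emph{long} if $s_1,\dots,s_{g-1}$ and $c=m_g$ are fixed and $s_g$
is macroscopic. A long cusp is \emph{prepared} if also $t$ is fixed and
$m_1,\dots,m_{g-1}$ are macroscopic.
\end{dfn}

We begin with real curves. Let $\lambda_0<\dots<\lambda_{2h}$. Let
$\alpha_j$ encircle the gap $[\lambda_{2j-1},\lambda_{2j}]$, and let
$\beta_j-\beta_{j-1}$ encircle the band
$[\lambda_{2j-2},\lambda_{2j-1}]$, where $\beta_0=0$. Orient the cycles
so that $U_j>0$, and put $U_0=0$. The matrix $B$ is imaginary. The next
lemma is in the spirit of \cite{MO}, and its local part is the usual
argument for isoperiodic deformations \cite{GS,GK}.

\begin{lem}\label{lem:real}
The numbers $U_j-U_{j-1}$ and $(\ii B^{-1}U)_j$ define a diffeomorphism
from the space of these real curves onto $\R_{>0}^{2h}$.
\end{lem}

\begin{proof}
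Let $dp_i=P_i\,d\lambda/2w$, with $P_i$ monic of degree $h$, have zero
integrals over the gaps for $i=1$ and over the bands for $i=2$. Then
$P_1$ has a zero inside each gap and $P_2$ inside each band. By the
bilinear relations, our numbers are the integrals of $|dp_1|$ over the
bands and of $|dp_2|$ over the gaps. Their signs are checked near a
nodal curve.

Suppose a first-order variation preserves them. Then the variations
$\dot p_i$ at fixed $\lambda$ are single-valued and vanish at infinity.
So $\dot p_i=C_i/w$, with $\deg C_i\leqslant h$ and
$C_i(\lambda_j)=-\dot\lambda_jP_i(\lambda_j)/2$. The polynomial
$C_1P_2-C_2P_1$ has $2h+1$ zeros, so it vanishes. As $P_1,P_2$ are
coprime, $C_i=\mathrm{const}\cdot P_i$ with one constant, and the
variation is a shift of $\lambda$. Thus the map is a local
diffeomorphism.

It remains to prove properness. The map is homogeneous, so let
$\lambda_0=0$ and $\lambda_{2h}=1$. Some band or gap has length at least
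$1/2h$, and $|w|\leqslant1$ on it. Hence the sum of our numbers is
bounded below. Up to a constant factor, the numbers are the Riesz masses
of the bands for $|\im\int_0^\lambda dp_1|$ and of the gaps for
$|\operatorname{Re}\int_0^\lambda dp_2|$. These nonnegative subharmonic
functions are uniformly bounded on $|\lambda|=3$. By Jensen's formula
the masses are bounded, and the mass of an interval tends to zero with
its length. So the map is proper, and hence a diffeomorphism.
\end{proof}

Now let $\mu_j\ne0$ be fixed integral forms, and let $\nu_j$ be integral
forms for which all $n_j$ are macroscopic. Call a primitive vector $a$
\emph{regular} if the limits of $n_j/(n|\mu_j(a)|)$ in $(0,\infty]$ are
distinct. Let $\prec_a$ order the indices by decreasing limit.

Complete a regular $a$ to an oriented basis, and put $\tau=\ii\eta n$
with a small fixed $\eta>0$. By \eqref{eq:zero}, Lemma \ref{lem:solve}
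gives a solution in an adapted basis. We call it the \emph{chamber}
$(\mu,\nu)_a$. It is unchanged by $\nu_j\to\nu_j+k\mu_j$.

\begin{lem}\label{lem:turn}
If $a$ and $a'$ are regular, then $(\mu,\nu)_a$ and
$(\mu,\nu+S\mu)_{a'}$ lie in one family. Here $S$ is a symmetric matrix
depending only on $\mu$ and the two orders. We have $S_{jl}=\pm1$ if the
orders disagree on $j,l$, and $S_{jl}=0$ otherwise. In particular, the
ordered pairs of colours \eqref{eq:col} are unchanged.
\end{lem}

\begin{proof}
Go down the imaginary axis from $\ii\eta n$ to $\ii$. Follow a fixed
path to $\tau'=\ii$, where $\tau'$ is the modulus for $a'$, and go up to
$\tau'=\ii\eta n$.

If $\mu_j$ and $\mu_l$ are not proportional, then $U_l^0/U_j^0$ stays in
the open upper or lower half-plane. Otherwise it is a real constant.
Together with regularity, this shows that $U^0$ is separated along the
whole path and that $\Theta^0$ stays on the principal branch.

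For $\tau=\ii v$ with $1\leqslant v\leqslant\eta n$, the number
$\im B_{jj}^0$ has order $n/v\geqslant1/\eta$ if $\mu_j(a)\neq0$, and
order $nv$ otherwise. A bounded $\Theta$ changes it by $O(1)$ and $O(v)$
respectively, and changes $n_j$ by $O(1)$. The other two parts of the
path are treated in the same way. So Lemma \ref{lem:solve} applies along
the path. At its end the adapted logarithm differs from the continued
one by $\pm\pi\ii$ exactly for the pairs whose order has changed.
\end{proof}

Given a wide cusp, put $h=g$. Given a prepared long cusp, put $h=g-1$.
With $s_0=t_0=0$, define for $j\leqslant h$
\begin{equation}\label{eq:columns}
\begin{gathered}
d_j=s_j-s_{j-1},\qquad r_j=t_j-t_{j-1},\qquad M_j=m_j+\dots+m_h,\\
\mu_j=(d_j,r_j),\qquad \nu_j=(0,-M_j).
\end{gathered}
\end{equation}
In the long case keep $\mu_g=(0,c)$ and $\nu_g=(s_g,t_g)$. Thus the Young
diagram with $m_j$ rows of length $s_j$, $j\leqslant h$, is cut into
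columns of \emph{widths} $d_j$ and \emph{heights} $M_j$.

\begin{lem}\label{lem:entry}
The cusp and the chamber $(\mu,\nu)_a$ defined by \eqref{eq:columns} lie
in one family.
\end{lem}

\begin{proof}
Let $x_j=\lim m_j/n$ for $j\leqslant h$. Put $\tau=\ii yn$ with
$\eta\leqslant y\leqslant y_0$, where $y_0$ is large and fixed. In the
wide case the equations $U=s$, $\tau U=t+Bm$ tend to
\begin{equation}\label{eq:limit}
U=s,\qquad \ii B^{-1}U=x/y.
\end{equation}
In the long case use the coordinates $R_0,U_g,Q_g$ given by Lemma
\ref{lem:chart}(b). The equations with index $g$ say that $U_g=s_g$ and
that $Q_g$ equals a holomorphic function of size
$\exp(-2\pi yns_g/c+O(n))$. The other equations tend to \eqref{eq:limit}
in genus $h$.

By Lemma \ref{lem:real}, the system \eqref{eq:limit} has a unique real
solution $R_y$, and it is nondegenerate. The implicit function theorem
gives a locally unique exact solution near $R_y$, holomorphic in $\tau$
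near our segment. We identify its two ends.

For $y\geqslant y_0$ the cusp is given by Lemma \ref{lem:solve}. At
$y=y_0$ it tends to the solution of \eqref{eq:limit} given by the same
lemma. By uniqueness that solution is invariant under complex
conjugation, so its $\kappa_j$ are real and its $\delta_j$ are positive.
Hence it is $R_{y_0}$.

At $y=\eta$ use the basis
$\alpha_j'=\beta_{j-1}-\beta_j$, $\beta_j'=\alpha_j+\dots+\alpha_h$
($j\leqslant h$). In this basis $[a]$ and $[b]$ have the coordinates
\eqref{eq:columns}. On a real curve it is the unique basis in which
$\alpha'_j$ encircles the $j$th band, $B'$ is imaginary and
$U_j'/\ii>0$. The chamber tends to the solution of
\[
U'=B'd,\qquad \ii\eta U'=-\lim M/n
\]
given by Lemma \ref{lem:solve}. By uniqueness, this solution has
imaginary $\kappa_j$ and $B'$, and positive $\delta_j$. So it is a real
curve with exactly this basis, and it satisfies \eqref{eq:limit}. Hence
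it is $R_\eta$.
\end{proof}

For the chamber \eqref{eq:columns}, let $\chi_{2j-2},\chi_{2j-1}$ be the
colours \eqref{eq:col} for $j\leqslant h$, and let
$\chi_{2h}=\sum\mu_l$. We call $\chi_0,\dots,\chi_{2h}$ the \emph{chain}
of the cusp and $(\chi_{2j-2},\chi_{2j-1})$ its $j$th \emph{band}. By
\eqref{eq:gapcol}, the $j$th gap has colours $\chi_{2j-1},\chi_{2j}$. If
$m_j$ is odd, changing the parity of $t_j$ interchanges them.

Conversely, take any sequence $\chi_0,\dots,\chi_{2g}$ with sum zero and
$\chi_{2j-1}(a)=\chi_{2j}(a)$ for all $j$. It is the chain of a wide cusp
precisely when
\begin{equation}\label{eq:chain}
\mu_j\equiv\chi_{2j-2}+\chi_{2j-1},\qquad
\nu_j\equiv\chi_0+\dots+\chi_{2j-2}\pmod 2.
\end{equation}

\begin{lem}\label{lem:exit}
Let $a,a'$ be regular and let $\mu_j(a')=0$. Then the family of
$(\mu,\nu)_a$ has a long cusp with the following properties. Its number
$c$ is the greatest common divisor of the values of $\mu_j$. Its last
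gap has the colours of the $j$th pair. The number
$\gcd(s_1,\dots,s_{g-1})$ divides $\mu_l(a')$ and $\nu_l(a')$ for all
$l\ne j$.
\end{lem}

\begin{proof}
Pass to $a'$ by Lemma \ref{lem:turn}. By \eqref{eq:zero}, $2g-1$ roots
are now at bounded distance from one another. The $j$th pair is
exponentially narrow and lies at a distance of order $n^2$ from them.

Continue to $\tau'=\ii\infty$ within $\im\tau'\geqslant\eta n$, avoiding
the discrete set of exceptional points of the family. The discs of Lemma
\ref{lem:hill} have bounded radius on this path, and a distant disc holds
at most two roots. So the $2g-1$ roots stay bounded, and the pair stays
in one isolated disc. We reach a long cusp whose last $\alpha$-cycle is
$\pm\alpha_j$. The assertions follow from $[a']=\sum s_l\alpha_l$ and
$m_g=\alpha_g\cdot[b']$ at that cusp.
\end{proof}

\section{\texorpdfstring{$p$}{p}-adic continuation between cusps}

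Here the gaps carry labels and the $s_j$ need not be increasing. A prime
$p$ is \emph{private} for $(i,k)$ if it divides $s_k-s_i$ and does not
divide
\[
D_k=2\prod_{j\ne k}s_j\prod_{j<l;\ j,l\ne k}(s_j^2-s_l^2).
\]

\begin{thm}\label{thm:move}
Let $s_k>2s_i$, and let $p$ be private for $(i,k)$. Define $(s',m')$ by
\begin{equation}\label{eq:move}
s_k'=s_k-2s_i,\qquad m_i'=m_i+2m_k,
\end{equation}
leaving the other entries unchanged.
\begin{enumerate}
\item A family has a cusp $(s,m,t)$ with given colours of the gaps if
and only if it has a cusp $(s',m',t')$ with the same colours and
direction.
\item If $p\nmid\prod m_j$, then adding $2m_k$ to $t_i$ and $2m_i$ to
$t_k$ does not change the family of $(s,m,t)$.
\end{enumerate}
\end{thm}

\begin{proof}
Identify $\Bc$ with $\Bc_p$ as fields. The cusps are then the points of
the families over the field of Puiseux series in $q$ which lie over the
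Tate curve $\Bc_p^*/q^{2\Z}$. They are distinguished by the limits of the
roots and by \eqref{eq:lead}. Put $\sigma=s_k-s_i$, and choose
$\vartheta\in p^{\Q}$ close to $1$ with $|\sigma|<\vartheta<1$.

\emph{The groups.} Consider the polydisc
\begin{gather*}
|x|\leqslant1,\qquad |\Delta/\sigma-1|\leqslant\vartheta^{1/2},\qquad
|\kappa_j-s_j|\leqslant\vartheta^{1/2}\quad(j\ne k),\\
|\rho|\leqslant\vartheta,\qquad |\veps_j|\leqslant\vartheta\quad(j\ne i,k).
\end{gather*}
Put $A=\Delta x$, $A'=\Delta(x-1)$ and
\[
\veps_i=AA',\qquad \kappa_k=\kappa_i+A\sqrt{1+\rho},\qquad
\veps_k=A^2\rho.
\]
The involution $\iota_i\iota_k\iota_i$ is given by the same formulas as
$\iota_k$, with $A'$ in place of $A$. So the regions $|x|=1$ and
$|x-1|=1$, which cover the polydisc, are symmetric. Passing from one to
the other replaces $\gamma_k$ by an element $\gamma_k'$ which equals
$2\gamma_i-\gamma_k$ in the abelianization.

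Let $|x|=1$. Put $X_j=\{|z-s_j|<1\}$ for $j\ne i,k$, and
\[
X_k=\{|z-\kappa_k|<|\sigma|\},\quad
X_i=\{|z-s_i|<1\}\setminus X_k,\quad X_0=\bigcup_{j>0}(-X_j).
\]
These sets are disjoint because $p$ is private. We have
$\iota_jX_l\subset X_j$ for $l\ne j$; for $(j,l)=(i,k)$ this uses
$|A-A'|=|\sigma|$. Moreover,
\[
|\iota_jz-\iota_jz'|=
\frac{|\veps_j|\,|z-z'|}{|z-\kappa_j|\,|z'-\kappa_j|}.
\]
So each of these maps contracts by a factor at most $\vartheta$, except
for $\iota_0$ and $\iota_i|_{X_k}$, which do not expand. Hence
Proposition \ref{utv:whit} applies when all $\veps_j\ne0$. Its series for
$U$ and products for $Q$ converge uniformly on the whole region.

\emph{The vector $U$.} The fixed points of $\gamma_j$ are
$\pm(\kappa_j^2-\veps_j)^{1/2}$, so $U_j=\kappa_j+O(\vartheta)$. Here
$O(\vartheta)$ denotes a quantity of absolute value at most $\vartheta$.
The fixed points of $\iota_k\iota_i$ are $\kappa_i+A(1+O(\vartheta))$ and
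$\kappa_i+A'(1+O(\vartheta))$. In the series for $U(\iota_k\iota_i)$,
only the terms $w=1$ and $w=\iota_0\iota_i$ are not contracted. Hence
\[
U_k-U_i=\Delta(1+O(\vartheta)).
\]
By symmetry and additivity, these estimates for $U_j$ $(j\ne k)$ and for
$U_k-U_i$ hold on the whole polydisc. So the equations $U=s$ determine
$\Delta$ and the $\kappa_j$ as analytic functions of $x,\rho,\veps_j$.

\emph{The periods.} Again let $|x|=1$. Up to inversion, each cross-ratio
in $Q_{jl}$ comes from a reduced word which does not begin with
$\iota_0,\iota_j$ and does not end with $\iota_0,\iota_l$. If the word is
not empty, it sends $\gamma_l^\pm$ outside $X_j\cup X_0$, while
$\gamma_j^\pm$ lie in this set. Thus $Q_{jj}/\veps_j$ and $Q_{jl}$
$(j\neq l)$ have no zeros. The same holds for the periods $Q'$ in the
region $|x-1|=1$, and
\[
Q_{jk}=Q_{ji}^2/Q_{jk}'\quad(j\ne k),\qquad
Q_{kk}=Q_{ii}^4\,Q_{kk}'/(Q_{ik}')^4.
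\]
It follows that the functions
\[
\frac{Q_{ii}}{x(x-1)},\qquad \frac{Q_{ik}}{x^2},\qquad
\frac{Q_{kk}}{x^4\rho}
\]
are invertible on the polydisc, as are the remaining $Q_{jj}/\veps_j$
and $Q_{jl}$. An invertible function on a polydisc is a constant times a
function congruent to $1$. Evaluating at $x=1$, $\rho=\veps_j=0$, we find
the absolute value $|\sigma|^2$ for the three displayed functions and
$1$ for the rest.

\emph{The curve of solitons.} If $U=s$ and
$\prod_lQ_{jl}^{m_l}=q^{2s_j}$, then $\zeta\mapsto(\zeta^{s_j})$ maps the
Tate curve to the Jacobian and defines a soliton of degree $n$. For
$q\ne0$ the equations on the periods are equivalent to
\begin{equation}\label{eq:Z}
\begin{aligned}
q^{2s_i}&=f_i\,x^{m_i+2m_k}(x-1)^{m_i},\\
\rho^{m_k}&=f_k\,q^{2(s_k-2s_i)}(x-1)^{2m_i},\\
\veps_j^{m_j}&=f_j\,q^{2s_j}\qquad(j\ne i,k).
\end{aligned}
\end{equation}
The $f$'s are invertible, with $|f_i|=|f_k|=|\sigma|^{2(m_i+m_k)}$ and
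$|f_j|=1$.

Let $Z$ be the affinoid defined by \eqref{eq:Z} and
$|q|\leqslant\vartheta$. For $\vartheta$ close enough to $1$, the
equations bound $|q|,|\rho|,|\veps_j|$ by a number smaller than
$\vartheta$. So $Z$ is proper, hence finite, over the disc
$|x|\leqslant1$. Every component of $Z$ has dimension at least one, and
therefore maps onto this disc. Its part with $q\ne0$ maps into a single
family, and the colours of each pair of roots are constant on it.

At $x=1$ the equations have $\prod m_j$ Puiseux solutions. For all $j$
they satisfy $\veps_j\sim c_jq^{2s_j/m_j}$, where $c_j$ runs over the
$m_j$th roots of a nonzero constant. Since $\kappa_j\to s_j$ and
$\delta_j\sim16\veps_j/\kappa_j^2$, these are all the cusps $(s,m,t)$.
At $x=0$ use the generator $\iota_i\iota_k\iota_i$, whose fixed points
tend to $2s_i-s_k=-s'_k$. In the same way we obtain all the cusps
$(s',m',t')$. This proves (1).

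Under the hypothesis of (2) we can extract roots of orders $2s_i$ and
$m_j$ from functions congruent to $1$. Multiplying $q,\rho,\veps_j$ by
such roots, we make the $f$'s constant. Then \eqref{eq:Z} is a Kummer
covering of the $x$-line of degree prime to $p$. A function
$x^u(x-1)^v$ is an $\ell$th power on the disc only if $\ell$ divides $u$
and $v$. So the components of $Z$ are separated by those monomials in
$x,x-1,q,\rho,\veps_j$ whose exponents lie in the rational span of the
relations \eqref{eq:Z}.

Assign weights $1$, $-(m_i+2m_k)/m_i$ and $-2(m_i+2m_k)/m_k$ to $x$,
$x-1$ and $\rho$, and weight zero to the other variables. The relations
are homogeneous for these weights. So the separating monomials do not
change when the leading coefficients of $x-1$ and $\rho$ at $x=1$ are
multiplied by $e^{-4\pi\ii m_k/m_i}$ and $e^{-4\pi\ii m_i/m_k}$. By
\eqref{eq:lead} this proves (2).
\end{proof}

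\begin{cor}\label{cor:twist}
Let $s_{j+1}>2s_j$ for all $j$, and let $\gcd(m_1,\dots,m_g)=1$. Suppose
that every pair $i<k$ has a private prime not dividing $\prod m_j$. Then
all cusps $(s,m,t)$ with given colours of the gaps lie in one family.
\end{cor}

\begin{proof}
We may add $2Sm$ to $t$ for any symmetric integer matrix $S$. The
vectors $Sm$ fill $\Z^g$. Now use \eqref{eq:gapcol}.
\end{proof}

\begin{cor}\label{cor:walk}
Let $g\geqslant3$, and let a family have a long cusp $(s,m,t)$. Change
$m_1,\dots,m_{g-1}$ by multiples of $2c$, and change $s_g$ so as to
preserve $n$, keeping all entries positive and $s_g$ macroscopic. Then
the family has a cusp with the new $s,m$ and the same colours of the
gaps. If $c=1$, it contains every long cusp with the same direction,
$s_1,\dots,s_{g-1}$, $c$ and colours of the gaps.
\end{cor}

\begin{proof}
We use the moves \eqref{eq:move} with $k=g$, for which $D_g$ is fixed. A
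private prime is missing only if all prime factors of $s_g-s_i$ divide
$D_g$. By P\'olya's theorem \cite{Po}, the differences between
consecutive integers of this kind tend to infinity.

If $s_g-s_i$ is such an integer, take $j\ne i,g$. Apply the move for
$j$, then the move for $i$, and then undo the move for $j$. The three
numbers which need private primes are $s_g-s_j$, $s_g-2s_j-s_i$ and
$s_g-2s_i-s_j$. Each differs from $s_g-s_i$ by a bounded nonzero amount,
so each has one. Hence every move is possible while $s_g$ is large.

If $c=1$, we can reach $m_j\leqslant2$ for all $j$. There the colours
determine the twist.
\end{proof}

\section{The main family}

Let $g\geqslant3$. Call a long cusp \emph{simple} if $c=1$ and
$\gcd(s_1,\dots,s_{g-1})=1$. For a fixed $L$, call a cusp
\emph{$L$-typical} if $s_g\leqslant L$, all $m_j\geqslant n/L$, and
$\gcd(m_j,m_l)\leqslant L$ for $j\ne l$.

\begin{lem}\label{lem:simple}
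A primitive family with an $L$-typical cusp has a simple long cusp.
\end{lem}

\begin{proof}
The subgroup generated by $2s$ has bounded index in $\prod\Z/m_j$. So,
without leaving the family, we can choose $t$ freely in a fixed class
modulo a fixed integer. Choose $r_2,\dots,r_g$ rapidly increasing. Then
the kernel of $\mu_1$ is regular, and Lemmas \ref{lem:entry} and
\ref{lem:exit} give a long cusp.

Now take any long cusp, and put $g_j=\gcd(m_j,2c)$ for $j<g$. By
Corollary \ref{cor:walk} and the prime number theorem for progressions,
we may assume that the $m_j/g_j$ are distinct macroscopic primes. Adding
multiples of $4cs$ to $t$, we can then choose each $t_j$, $j<g$, freely
in a fixed class modulo $g_j$. Fix such a choice and an index $j<g$.
Change the $r_l$ by multiples of $2c$ so that
$\gcd(d_j,r_j)=\gcd(d_j,r_j,2c)$ and the kernel $a'$ of $\mu_j$ is
regular. Lemmas \ref{lem:entry} and \ref{lem:exit} give the following.
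\begin{itemize}
\item[$(*)$] The family has a long cusp with $c'=\gcd(d_j,r_j,2c)$,
whose last gap has the colours of the $j$th band.
\end{itemize}

Take $c$ minimal over all subsequences. Since $c'\mid2c$ and
$c'\geqslant c$, we have $c\mid c'$ for all choices in $(*)$. So $c$
divides $s_j$, $t_j$ and $m_j$ for $j<g$. Then both $[a]$ and $[b]$ are
multiples of $\alpha_g$ modulo $c$. By primitivity, $c=1$.

Suppose first that the chain of this cusp is not constant. After
interchanging the colours of a gap if necessary, some band $j$ has two
different colours. Then $(*)$ gives $c'=1$. If the new cusp were not
simple, a prime $\ell$ would divide $\mu_l(a')$ and $\nu_l(a')$ for all
$l\neq j$. Since $\mu_g=(0,1)$, the vector $a'$ would be proportional to
$a$ modulo $\ell$. Together with $\mu_j(a')=\nu_j(a)=0$, this gives
$[a]\equiv0\pmod\ell$, contrary to primitivity.

Suppose now that the whole chain has one colour $\mathsf A$. By
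primitivity the last gap has two other colours $\mathsf B\ne\mathsf C$.
Then $(*)$ gives a cusp with $c=2$. Its chain contains $\mathsf B$ and
$\mathsf C$ once each, and its other entries are $\mathsf A$. Only one
entry of a chain is outside the bands. So some band has colours
$\{\mathsf A,\mathsf B\}$ or $\{\mathsf A,\mathsf C\}$, unless
$\{\mathsf B,\mathsf C\}$ is a band. In that case we obtain such a band
by interchanging the colours of the next gap. Applying $(*)$ to this
band gives $c=1$ and a nonconstant chain, which is the first case.
\end{proof}

We shall use twice the elementary sieve for coprime values of linear
forms. In a large convex region of an affine lattice of rank at least
two, impose finitely many congruences. At every other prime exclude
finitely many given affine subspaces of codimension at least two. The
primes above $\ell_0$ remove a proportion $O(1/\ell_0)+o(1)$ of the
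points. So points remain, provided that some residue class remains at
each prime.

\begin{lem}\label{lem:rich}
Let a family $\F$ have a simple long cusp. Number the colour pairs of its
gaps in any way. Fix $X\geqslant2$ and an odd integer $N$. Then there are
a fixed vector $s$, with $s_{j+1}>Xs_j$ and with the parities prescribed
by these pairs, and a finite set $P$ of primes greater than $2g$ and not
dividing $N\prod s_j$, such that:
\begin{enumerate}
\item the widths $d_j$ are prime to $N$, and at least two of them are
nonzero modulo each odd prime;
\item $\F$ contains every wide cusp $(s,m,t)$ with the same direction and
these colours of the gaps, for which $\gcd(m_1,\dots,m_g)=1$ and no $m_j$
has a prime factor in $P$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1.} Prepare the long cusp by Corollary \ref{cor:walk}. Let
$d^0_1,\dots,d^0_{g-1}$ be its widths and $\chi_0,\dots,\chi_{2g-2}$ its
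chain. We have $\chi_{2i}(a)\equiv s_i$, and both parities occur because
the cusp is simple. So for some $i$ the last gap has colours $\chi_{2i}$
and $\chi_{2i}+(0,1)$. Insert these two colours, in this order, just
before $\chi_{2i}$, as a new band labelled $*$. The new chain has length
$2g+1$, and its gaps have the same colour pairs as the long cusp.

Put $E=2\prod d_j^0$ and $a'=a+Eb$. Let $\mu_*=(0,1)$ and
$\mu_j=(d^0_j,r_j)$, where the $r_j$ have the parities given by the chain
and
\begin{equation}\label{eq:cone}
r_1/d_1^0>\dots>r_{g-1}/d_{g-1}^0>0.
\end{equation}
In the basis $(a',b)$ these forms give the widths $E$ and $d_j^0+Er_j$.
Let $s(r)$ be the vector of their partial sums, in the order of the new
chain. We claim that, for \emph{every} macroscopic $m$ with the right
parities and $s(r)\cdot m=n$, the wide cusp with these forms $\mu$ lies
in $\F$.

Let $M_j,M_*$ be its heights. Enter its chamber by Lemma
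\ref{lem:entry} and pass to $a$ by Lemma \ref{lem:turn}. We have
$n_j/\mu_j(a)=(1+Er_j/d_j^0)M_j$ and $\mu_*(a)=0$. So by
\eqref{eq:cone} only the index $*$ changes its place. Therefore
$\nu_j(a)=EM_j$ is unchanged, and it is removed by subtracting an even
multiple of $\mu_j$. We obtain the chamber of a prepared long cusp with
widths $d^0_j$, with $c=1$ and with the original colours. Lemma
\ref{lem:entry} and Corollary \ref{cor:walk} prove the claim.

\emph{Step 2.} We may assume that $N$ is divisible by the odd primes
dividing $E$. Fix $r$ modulo $2N$. Since the $d_j^0$ are coprime, $s(r)$
is a primitive vector. The operations $s_k\to s_k+2s_i$ generate the
finite group $SL_g(\Z/N)$. So some word in them takes $s(r)$ to
$(1,2,\dots,g)$ modulo $N$, in the prescribed numbering. Continue the
word by adding a large multiple of $2Ns_j$ to $s_{j+1}$, for
$j=1,\dots,g-1$ in turn. The resulting vector $s$ has $s_{j+1}>Xs_j$ and
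$d_j\equiv1\pmod N$.

We need a private prime for each letter of the word, and one for each
pair $i<k$ in the final vector. The latter primes will form $P$. Each
difference $\sigma$ concerned is a linear form in $s(r)$ with
nonnegative coefficients, at least two of which are positive. As $r$
varies, $s(r)$ runs over an affine hyperplane not containing $0$, on
which one width equals $E$. Hence $\sigma$ is not constant there. It is
also not proportional to any linear factor of the corresponding $D_k$.
So any large prime is private for a suitable class of $r$ modulo that
prime. We use a different prime for each condition.

Finally, modulo a prime $\ell\nmid2N$, the map $r\mapsto d$ is a
bijection onto an affine hyperplane not containing $0$. At most
$g<\ell^{g-1}$ of its points lie on the coordinate axes. At the large
private primes we can avoid these points within $\sigma=0$. The sieve
now gives $r$ satisfying \eqref{eq:cone}, all our congruences, and (1).

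Given $m$ as in (2), undo the word by the moves \eqref{eq:move}. They
only increase the $m_j$, so Step 1 applies to the result. By Theorem
\ref{thm:move}, $\F$ has a cusp $(s,m,t)$ with the given colours. By
Corollary \ref{cor:twist} it contains all of them.
\end{proof}

\begin{lem}\label{lem:join}
If two families of the same type have simple long cusps in different
directions, they coincide.
\end{lem}

\begin{proof}
Choose an oriented basis $(a,b)$ which represents the two directions. For
the second family we use the basis $(b,-a)$.

\emph{Common bands.} Identify the roots of the two cusps so as to
preserve colours, and add the point $\infty$. Each cusp gives a perfect
matching of these $2g+2$ points: it consists of the gaps and of the edge
from the unpaired root to $\infty$.

There is a third matching which forms a single cycle with each of these
two. Indeed, choose an edge belonging to neither, delete its ends, join
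their partners in each matching, and proceed by induction. Such an edge
exists as long as four points remain. A family with a simple cusp is
primitive, so three colours occur. We can therefore start with two roots
whose colours differ by $(1,1)$.

Traverse each cycle from $\infty$, beginning with the unpaired root. We
obtain two chains with the same bands, up to order and orientation.
Number the bands in the first order. One band has colour difference
$(1,1)$.

Apply Lemma \ref{lem:rich} to the second family, with its gaps numbered
along the second chain. It gives widths $d_j'$, which we index by the
bands, and a set $P'$. Then apply it to the first family and the first
chain. Take $N$ divisible by the primes in $P'$ and by the odd primes
dividing $\prod d_j'$. Take $X$ so large that
$d_{j+1}/d_{j+1}'>3d_j/d_j'$. We obtain widths $d_j$ and a set $P$.

\emph{A common chamber.} Put $\mu_j=(d_j,d_j')$, and let $S$ be the
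matrix of Lemma \ref{lem:turn} for the two orders. For $v\in\Z^g$ put
\[
K=S+\operatorname{diag}(v),\qquad M=Kd',\qquad M'=Kd,\qquad \nu=(0,-M).
\]
Then $\nu+K\mu=(M',0)$. Take $v_j$ even if the $j$th band has the same
orientation in both chains, and odd otherwise.

By \eqref{eq:col}, the two vectors $\nu$ prescribed modulo $2$ by
\eqref{eq:chain} differ by $K\mu$. The first vanishes on $a$ and the
second on $b$. So they equal $(0,M)$ and $(M',0)$. Thus $M$ and $M'$
have the parities required by the two chains. In particular
$d\cdot M\equiv n\pmod2$, and each of $M,M'$ has an odd entry, since each
chain has a gap of two colours.

It remains to choose $v$. The degree condition is
\begin{equation}\label{eq:deg}
\sum d_jd_j'v_j=n-d\cdot Sd'.
\end{equation}
One product $d_jd_j'$ is odd. Modulo an odd prime, one of $d,d'$ has no
zero entry and the other is nonzero. So the products are coprime. Hence
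the solutions of \eqref{eq:deg} with our parities form a translate of a
fixed lattice of rank $g-1$. Modulo each odd prime this translate covers
the hyperplane \eqref{eq:deg}.

We take $v$ in the open cone where the $d_jv_j$ are positive, decrease
in the second order, and lie within a factor $2$ of one another. In this
cone the $d_j'v_j$ decrease in the first order. So $M$ and $M'$ are the
heights of two wide cusps, with multiplicities $m$ and $m'$.

For $\ell\in P$ all $d_j'$ are units modulo $\ell$. So $m$ runs over all
solutions of $s\cdot m\equiv n$, and we can make all $m_j$ nonzero. The
same holds for $P'$ and $m'$. For any other odd prime, each of the
conditions $M\equiv0$ and $M'\equiv0$ fixes at least two coordinates of
$v$. They define two proper affine subspaces of the hyperplane, which
cannot cover it. For large primes each is at most a point. By the sieve
there is $v$ for which both cusps satisfy condition (2) of Lemma
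\ref{lem:rich}.

Thus the two cusps lie in the two given families. Lemmas
\ref{lem:entry} and \ref{lem:turn} join them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix an admissible type $T$. Its $2g+1$ colours have sum zero. A direction
$a$ divides the four colours into two lines, $\chi(a)=0$ and
$\chi(a)=1$. The second line carries a positive even number of roots.

We want to divide the roots into $g$ pairs lying within the lines, and
one unpaired root on the first line. One pair should have two colours,
and a different pair should lie on the second line. Since three colours
occur, this is possible unless the first line carries one colour and the
second carries exactly two roots. That happens for at most one
direction.

Given such a division, \eqref{eq:gapcol} prescribes the parities of
$s_j$ and $m_j$, and by \eqref{eq:type} they are compatible with
$s\cdot m=n$. Take $m_g=1$ for the pair of two colours and $s_1=1$ for
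the other chosen pair. Fix the remaining $s_j,m_j$ with $j<g$, and choose
the twist by \eqref{eq:gapcol}. We obtain simple long cusps of type $T$
in at least two directions.

Next fix all of $s$, with $s_1=1$. Let $m_2,\dots,m_g$ vary over
intervals of length proportional to $n$, with the prescribed parities
and with no odd common factor of $m_2,m_3$. Each choice gives at least
$2^{-g}\prod m_j$ primitive cusps of type $T$. So there are at least
$2C_gn^{2g-1}$ primitive sheets of type $T$, for some $C_g>0$.

Now let two primitive families of type $T$ have $L$-typical cusps. By
Lemma \ref{lem:simple} both have simple long cusps. If the directions
differ, the families coincide by Lemma \ref{lem:join}. If the directions
agree, both coincide with the family of a simple long cusp in another
direction. This holds along a subsequence of any sequence of degrees.
Hence, for each $L$ and all large $n$, the $L$-typical primitive cusps of
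type $T$ lie in one family.

It remains to count the other cusps. For given $s$ there are at most
$n^{2g-1}/(s_1s_2^2\cdots s_g^2)$ cusps, and the sum of these
coefficients over $s_1<\dots<s_g$ converges. So, with an error of at most
$\veps n^{2g-1}/2$, we may restrict $s$ to a finite set. For each $s$ in
it, $O(n^{g-1}/L)$ vectors $m$ have an entry smaller than $n/L$. Since
$g\geqslant3$, the number with $\gcd(m_j,m_l)>L$ is at most
$n^{g-1}\sum_{k>L}k^{-2}$ for each pair $j\ne l$. Each $m$ has at most
$n^g$ twists. For large $L$, at most $\veps n^{2g-1}$ cusps are therefore
not $L$-typical. We may assume $\veps<C_g$, and the theorem follows.
\end{proof}

\section*{Concluding remarks}

Two related classification problems have complete solutions. Eremenko,
Gabrielov, Mondello and Panov \cite{EGMP} found the components of the
space of Lam\'e functions. That problem concerns the roots of one
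polynomial $R$, whereas ours concerns the polynomials themselves.
Bogatyrev and Gendron \cite{BG} found the components of the space of
solvable Pell--Abel equations, where one differential has integral
periods. Both proofs use a flat structure which can be deformed freely.
For elliptic solitons two differentials have integral periods and only
one modulus remains. This is why we connect cusps through different
completions of the ground field.

Theorem \ref{thm:main} leaves two questions open. The proof gives no rate
of decay for the exceptional proportion. It also does not decide whether,
for large $n$, each admissible type has exactly one primitive family.

\appendix
\section{Simplest cusps of genus three}

The table follows from Theorem \ref{thm:cusps} and \eqref{eq:gapcol}. The
colours are ordered as $(0,0)$, $(0,1)$, $(1,0)$, $(1,1)$.
\[
\begin{array}{c|c|c|l}
n&s&m&\text{types of the cusps}\\ \hline
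6&(1,2,3)&(1,1,1)&(1,2,2,2)\\ \hline
7&(1,2,4)&(1,1,1)&(2,3,1,1)\\
 &(1,2,3)&(2,1,1)&(2,1,3,1),\ (2,1,1,3)\\ \hline
8&(1,2,5)&(1,1,1)&(1,2,2,2)\\
 &(1,3,4)&(1,1,1)&(1,2,2,2)\\
 &(1,2,3)&(3,1,1)&(1,2,2,2)\ \text{three times}\\
 &(1,2,3)&(1,2,1)&(1,2,2,2),\ (3,0,2,2)\\
 &(1,2,4)&(2,1,1)&(3,2,0,2),\ (3,2,2,0)
\end{array}
\]
The first row is the Lam\'e potential $12\wp(x)$. Its spectral
polynomial, listed in \cite{Sm02}, has factors of degrees $1,2,2,2$.

\begin{thebibliography}{99}
\bibitem{AMM} H.~Airault, H.~P. McKean, J.~Moser, \emph{Rational and
elliptic solutions of the Korteweg--de Vries equation and a related
many-body problem}, Comm. Pure Appl. Math. \textbf{30} (1977), 95--148.
\bibitem{BBEIM} E.~D. Belokolos, A.~I. Bobenko, V.~Z. Enol'skii,
A.~R. Its, V.~B. Matveev, \emph{Algebro-geometric approach to nonlinear
integrable equations}, Springer, 1994.
\bibitem{BG} A.~Bogatyrev, Q.~Gendron, \emph{The space of solvable
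Pell--Abel equations}, arXiv:2306.00884.
\bibitem{CWW} Y.-C. Chou, C.-L. Wang, P.-S. Wu, \emph{A theory of
generalized Lam\'e curves}, arXiv:2604.21880.
\bibitem{Da} G.~Darboux, \emph{Sur une \'equation lin\'eaire}, C. R.
Acad. Sci. Paris \textbf{94} (1882), 1645--1648.
\bibitem{DN} B.~A. Dubrovin, S.~P. Novikov, \emph{Periodic and
conditionally periodic analogs of the many-soliton solutions of the
Korteweg--de Vries equation}, Soviet Phys. JETP \textbf{40} (1975),
1058--1063.
\bibitem{EGMP} A.~Eremenko, A.~Gabrielov, G.~Mondello, D.~Panov,
\emph{Moduli spaces for Lam\'e functions and Abelian integrals of the
second kind}, arXiv:2006.16837.
\bibitem{Fay} J.~Fay, \emph{Theta functions on Riemann surfaces},
Lecture Notes in Math. 352, Springer, 1973.
\bibitem{GP} L.~Gerritzen, M.~van der Put, \emph{Schottky groups and
Mumford curves}, Lecture Notes in Math. 817, Springer, 1980.
\bibitem{GW} F.~Gesztesy, R.~Weikard, \emph{Picard potentials and Hill's
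equation on a torus}, Acta Math. \textbf{176} (1996), 73--107.
\bibitem{GS} P.~G. Grinevich, M.~U. Schmidt, \emph{Period preserving
nonisospectral flows and the moduli space of periodic solutions of
soliton equations}, Physica D \textbf{87} (1995), 73--98.
\bibitem{GK} S.~Grushevsky, I.~Krichever, \emph{Real-normalized
differentials and the elliptic Calogero--Moser system}, arXiv:1108.4211.
\bibitem{HL} P.~Hubert, S.~Leli\`evre, \emph{Prime arithmetic
Teichm\"uller discs in $\mathcal H(2)$}, Israel J. Math. \textbf{151}
(2006), 281--321.
\bibitem{Kr} I.~M. Krichever, \emph{Elliptic solutions of the
Kadomtsev--Petviashvili equation and integrable systems of particles},
Funct. Anal. Appl. \textbf{14} (1980), 282--290.
\bibitem{MD} Yu.~Manin, V.~Drinfeld, \emph{Periods of $p$-adic Schottky
groups}, J. Reine Angew. Math. \textbf{262/263} (1973), 239--247.
\bibitem{MO} V.~A. Marchenko, I.~V. Ostrovskii, \emph{A characterization
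of the spectrum of Hill's operator}, Math. USSR Sb. \textbf{26} (1975),
493--554.
\bibitem{Mc} C.~T. McMullen, \emph{Teichm\"uller curves in genus two:
discriminant and spin}, Math. Ann. \textbf{333} (2005), 87--130.
\bibitem{Po} G.~P\'olya, \emph{Zur arithmetischen Untersuchung der
Polynome}, Math. Z. \textbf{1} (1918), 143--148.
\bibitem{Sm94} A.~O. Smirnov, \emph{Finite-gap elliptic solutions of the
KdV equation}, Acta Appl. Math. \textbf{36} (1994), 125--166.
\bibitem{Sm02} A.~O. Smirnov, \emph{Elliptic solitons and Heun's
equation}, The Kowalevski property, CRM Proc. Lecture Notes 32, Amer.
Math. Soc., 2002, 287--305.
\bibitem{Tr} A.~Treibich, \emph{Hyperelliptic tangential covers and even
elliptic finite-gap potentials, back and forth}, arXiv:2501.16483.
\bibitem{TV} A.~Treibich, J.-L. Verdier, \emph{Solitons elliptiques},
The Grothendieck Festschrift, vol.~III, Birkh\"auser, 1990, 437--480.
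\end{thebibliography}
\end{document}
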